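\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage{microtype}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hh}{\mathrm h}
\newcommand{\vv}{\mathrm v}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\title[Non-rigidity of elliptic and parabolic systems]
{Non-rigidity of Diophantine elliptic and parabolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth diffeomorphism which satisfies Khanin's Diophantine
condition, and whose derivative grows at most polynomially, is geometrically
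rigid only if it acts on the circle. In higher dimension every such map is
topologically conjugate to a $C^\infty$ diffeomorphism to which it is not $C^1$,
or even bi-H\"older, conjugate. Every such flow in dimension at least three is
topologically conjugate to a $C^\infty$ flow to which it is not bi-H\"older orbit
equivalent. In particular, the rigidity conjecture of Forni--Kanigowski and Fayad
fails for every Diophantine Heisenberg nilflow, and in this class of systems no
condition on invariant distributions can imply geometric rigidity.
\end{abstract}

\maketitle

\section{Introduction}

A smooth dynamical system is \emph{geometrically rigid} if every homeomorphism
which conjugates it to another smooth system is a $C^1$ diffeomorphism. (Here
smooth means $C^\infty$, manifolds are closed and connected, and conjugacies of
flows preserve time.) Diophantine rotations of the circle are rigid by the
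theorems of M.~Herman \cite{He79} and J.-C.~Yoccoz \cite{Yo84}. There are
analogous results for critical circle maps \cite{KT07} and for foliations of
surfaces of genus two \cite{GU23}. All of these rest on one-dimensional dynamics,
and it is a basic problem to decide what remains of them in higher dimension.

R.~Krikorian conjectured that Diophantine translations of $\T^d$ are rigid (see
\cite{Kha18} and \cite[Question 1]{FaKr18}), and K.~Khanin proposed an extension
to arbitrary manifolds. Let $\phi_t$ be a smooth flow on $M$, or, with $t\in\Z$,
the iterates of a smooth diffeomorphism. We call the system \emph{Diophantine}
if there are $c,\tau>0$ such that, for all $x\in M$,
\begin{equation}\label{eq:D}
\dist(\phi_t x,x)\ge c\,t^{-\tau}\qquad\text{for all } t\ge1 .
\end{equation}

\begin{conjecture}[Khanin \cite{Kha18}]\label{conj:Kh}
A topological conjugacy between two Diophantine diffeomorphisms is smooth.
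\end{conjecture}

Khanin also suggested that \eqref{eq:D} need only be imposed on one of the two
maps, so that every Diophantine diffeomorphism would be geometrically rigid.

G.~Forni and A.~Kanigowski \cite{FoKa21} disproved Conjecture~\ref{conj:Kh}.
Each of their examples exploits a particular defect of the system: either a
Liouville factor, or invariant distributions which force a continuous solution of
the cohomological equation to be non-smooth, as happens for horocycle flows. They
proposed that rigidity is governed by the structure of the space of invariant
distributions. Diophantine Heisenberg nilflows have neither defect, and
\cite{FoKa21} contains rigidity theorems for their time changes and circle
extensions. This led to the following conjecture, which was also put forward by
B.~Fayad.

\begin{conjecture}[{\cite[Conjecture 1.8]{FoKa21}}]\label{conj:FK}
Every Diophantine Heisenberg nilflow, and more generally every Diophantine
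nilflow of step $2$, is geometrically rigid, with $C^\infty$ conjugacies.
\end{conjecture}

We show that beyond one-dimensional dynamics \emph{no} Diophantine elliptic or
parabolic system is rigid. We say that a system has \emph{polynomial growth} if
there are $C,\tau>0$ such that, for all $x\in M$,
\begin{equation}\label{eq:P}
\|D\phi_t(x)\|\le C(1+|t|)^{\tau}\qquad\text{for all } t .
\end{equation}

\begin{theorem}\label{thm:maps}
Let $f$ be a Diophantine diffeomorphism of polynomial growth on a manifold of
dimension at least $2$. There is a smooth diffeomorphism which is topologically
conjugate to $f$, but is not conjugate to $f$ by any bi-H\"older homeomorphism.

Hence a Diophantine diffeomorphism of polynomial growth is geometrically rigid if
and only if it acts on the circle.
\end{theorem}

An \emph{orbit equivalence} between flows is a homeomorphism which maps orbits
onto orbits.

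\begin{theorem}\label{thm:flows}
Let $\phi_\R$ be a Diophantine flow of polynomial growth on a manifold of
dimension at least $3$. There is a smooth flow which is topologically conjugate
to $\phi_\R$, but admits no bi-H\"older orbit equivalence with $\phi_\R$.
\end{theorem}

The new flow is therefore not $C^1$ conjugate to any time change of $\phi_\R$.

\begin{theorem}\label{thm:examples}
The conclusion of Theorem~\ref{thm:flows} holds for every Diophantine nilflow in
dimension at least $3$, for every non-trivial unipotent flow on the quotient of a
semisimple Lie group by a cocompact lattice, and for all smooth time changes of
these flows. In particular, Conjecture~\ref{conj:FK} fails for each of the flows
to which it refers.
\end{theorem}

Invariant distributions play no role here. The theorems apply equally to
horocycle flows, to Heisenberg nilflows, and to the toral translations of
Krikorian's conjecture. For horocycle flows, the examples of \cite{FoKa21} are
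time changes; ours show that the orbit foliation itself is not rigid.

The source of non-rigidity is local, and the hypotheses are needed only along one
invariant set.

\begin{theorem}\label{thm:local}
A smooth diffeomorphism in dimension at least $2$, or a smooth flow in dimension
at least $3$, is not geometrically rigid if \eqref{eq:D} and \eqref{eq:P} hold
for all $x$ in some non-empty compact invariant set. For instance, no symplectic
diffeomorphism with a Diophantine Lagrangian KAM torus is geometrically rigid.
\end{theorem}

The systems we construct are not claimed to be analytic, volume preserving, or
$C^\infty$ close to the original ones. For toral translations the last property
is excluded by KAM theory, and our results do not bear on local rigidity theorems
such as \cite{DFS23}. We do not know whether \eqref{eq:P} can be dropped.

\medskip
As in the method of Anosov and Katok \cite{AK70}, the new flow is a limit of
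conjugates $H_n\phi_tH_n^{-1}$ with $H_n=H_{n-1}\circ h_n$. However, there are no
fast periodic approximations to make the corrections small, and smallness has to
come from the previous conjugacy. The map $h_n$ is supported in a long thin flow
box, the $n$-th tower. Along the tower it performs a sequence of shear-like
\emph{moves} on the cross-section, and then undoes them. Each move of $h_{n+1}$
is performed while the $(n+1)$-th tower passes through the middle of the $n$-th.
At that place $h_n$ is designed to act as a \emph{gate}: it multiplies the vector
field of the move by a factor $e^{-L}$, smaller than any power of the width of
the $(n+1)$-th tower. The construction can be iterated because a gate is built
from a number of moves which is only polynomial in $L$, and because the gates for
all passages can be built simultaneously.

Several ingredients have appeared before. A vector field $V$ with $[W,V]=V$ is
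conjugate to arbitrarily small multiples of itself; P.~Berger, N.~Gourmelon and
M.~Helfter \cite{BGH22} used this to realize diffeomorphisms as renormalizations
of maps close to the identity. Their work follows that of D.~Turaev \cite{Tu15},
who approximated diffeomorphisms by compositions of H\'enon-like maps, and
Lemma~\ref{lem:onevar} is in that spirit. The generation of jets by shears and
overshears, also at finitely many points at once, comes from Anders\'en--Lempert
theory \cite{AL92,Fo99}. What is new is the inductive scheme in which each
generation of moves makes the next one small, along a single orbit of a given
flow and with uniform control of the conjugacies.

\medskip
In \S\ref{sec:gates} we define moves and gates and approximate gates by
compositions of shears. In \S\ref{sec:towers} we construct the towers, and in
\S\ref{sec:words} the moves to be performed in each of them. Convergence is proved
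in \S\ref{sec:limit}. The precise form of the theorems is stated and proved in
\S\ref{sec:main}.

\section{Shears and gates}\label{sec:gates}

This section involves no dynamics. We fix an integer $d\ge2$.

\subsection{Notation}
Points of $\R^d\times\R$ are written $(y,t)$. We put $Q_R=[-R,R]^d$ and
$\partial_i=\partial/\partial y_i$, and we let $\hat y_i\in\R^{d-1}$ be $y$ with
its $i$-th coordinate removed. A map is \emph{equivariant} if it has the form
$$
F(y,t)=\big(F^\hh(y),\,t+F^\vv(y)\big).
$$
For such maps, ``on $Q_R$'' means on $Q_R\times\R$. Maps of $\R^d$ are regarded
as equivariant maps with $F^\vv=0$. If $c$ is a map of $\R$, then $c_i$ denotes
the map which applies $c$ to the coordinate $y_i$.

We write $\|\cdot\|_k$ for the $C^k$ norm, and $|F|_k$ for the supremum of the
derivatives of $F$ of orders $1,\dots,k$. On a manifold these are measured in a
fixed finite atlas. If $|F_j|_k\le A$ for all $j$, with $A\ge2$, the chain rule
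gives
\begin{equation}\label{eq:comp}
|F_m\circ\dots\circ F_1|_k\le A^{C_km}.
\end{equation}
Suppose in addition that the $F_j$ are defined on all of $\R^d\times\R$, that
$|F_j|_{k+1}\le A$, and that $\|\tilde F_j-F_j\|_k\le\delta\le1$ on the domain of
$\tilde F_j$. Replacing one factor at a time, we get
\begin{equation}\label{eq:diff}
\|\tilde F_m\circ\dots\circ\tilde F_1-F_m\circ\dots\circ F_1\|_k
\le\delta A^{C_km}
\end{equation}
wherever the first composition is defined.

A \emph{word} is a finite sequence $U_1,\dots,U_m$ of complete vector fields,
called its \emph{letters}. Writing $\exp(U)$ for the time-one map of $U$, we call
$\exp(U_m)\circ\dots\circ\exp(U_1)$ the \emph{product} of the word. Its
\emph{stages} are the maps
$$
\exp(sU_j)\circ\exp(U_{j-1})\circ\dots\circ\exp(U_1),
\qquad 1\le j\le m,\quad 0\le s\le 1 .
$$

\subsection{Elementary words}
For $f\in C^\infty(\R^{d-1})$, the fields
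$$
f(\hat y_i)\,\partial_i,\qquad f(\hat y_i)\,y_i\,\partial_i,\qquad
f(\hat y_i)\,\partial_t
$$
are called the \emph{shear}, the \emph{overshear} and the \emph{delay} of index
$i$ and \emph{profile} $f$. We use the same names for their time-one maps. A word
with letters of these three kinds is \emph{elementary}. Every matrix of positive
determinant is a product of linear shears and linear overshears. Every element of
$SO(d)$ is a product of a bounded number of linear shears with bounded
coefficients.

The first lemma approximates a map of one variable by using a second variable,
after compressing it, as temporary storage.

\begin{lemma}\label{lem:onevar}
Let $c$ be a compactly supported smooth diffeomorphism of $\R$, and let
$1\le i\le d$. For $0<\eta\le1$ there is an elementary word of length $8$,
without delays, whose product $c_{i,\eta}$ satisfies
$$
\|c_{i,\eta}-c_i\|_k\le C_k\eta\quad\text{on }Q_4,\qquad\text{for all }k .
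$$
Two of its letters are overshears with constant profiles $\pm\log\eta$, and the
others do not depend on $\eta$. The maps of $\R^d$ given by its stages are
bounded in $C^1(Q_4)$, uniformly in $\eta$.
\end{lemma}

\begin{proof}
Write $y$ for $y_i$ and $x$ for any other coordinate. Perform in succession
$$
x\mapsto\eta x,\quad x\mapsto x+c(y),\quad y\mapsto y-c^{-1}(x),\quad
y\mapsto \frac{y}{(c^{-1})'(x)},\quad y\mapsto \frac y\eta ,
$$
and then the rotation $(x,y)\mapsto(-y,x)$, which is a product of three linear
shears. The first four maps send $(x,y)$ to
$\big(c(y)+\eta x,\,-\eta x\,\omega(\eta x,y)\big)$, where
$$
\omega(u,y)=\frac{1}{(c^{-1})'(c(y)+u)}\int_0^1(c^{-1})'(c(y)+su)\,ds
$$
is smooth and $\omega(0,y)=1$. The product of the word is therefore
$$
(x,y)\mapsto\big(x\,\omega(\eta x,y),\ c(y)+\eta x\big),
$$
which gives the estimate. Only the fifth letter could produce stages which are
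unbounded as $\eta\to0$. It multiplies the coordinate
$-\eta x\,\omega(\eta x,y)$ by a constant in $[1,1/\eta]$, so these stages are
bounded too.
\end{proof}

We call an equivariant map $F$ on $Q_1$ \emph{$m$-normal} if $F(0,0)=(0,0)$,
$DF^\hh(0)=I$ and $\|F-\id\|_{m+1}\le1$. For $0<\varepsilon\le1/3$ we define on
$Q_3$ the rescaled map
$$
F_\varepsilon(y,t)=\big(\varepsilon^{-1}F^\hh(\varepsilon y),\,
t+F^\vv(\varepsilon y)\big).
$$

\begin{lemma}\label{lem:jets}
For every $m\ge2$ there is $C_m$ with the following property. If $F$ is
$m$-normal and $0<\varepsilon\le1/3$, there is an elementary word of length at
most $C_m$ whose product $W$ satisfies
$$
\|W\circ F_\varepsilon-\id\|_m\le C_m\varepsilon^m\quad\text{on }Q_3 .
$$
Its profiles are polynomials of degree at most $m$, with coefficients bounded by
$C_m$, and by $C_m\varepsilon$ in the case of delays. If $F^\vv=0$ there are no
delays.
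\end{lemma}

\begin{proof}
For $k\ge2$ let $\mathcal V_k$ be the space of vector fields on $\R^d\times\R$
whose components are homogeneous polynomials of degree $k$ in $y$. Let
$\mathcal V_1$ be the space of fields $l(y)\partial_t$ with $l$ linear. We claim,
following \cite{AL92}, that $\mathcal V_k$ is spanned by conjugates, under
matrices of positive determinant, of
$$
y_2^k\,\partial_1,\qquad y_2^{k-1}y_1\,\partial_1,\qquad y_2^k\,\partial_t
$$
(of the last field only, if $k=1$).

The $k$-th powers of linear forms span the homogeneous polynomials of degree $k$.
So it suffices to consider $l(y)^k\partial_t$, for which the claim is clear, and
$l(y)^ke$ with $e\in\R^d$. The latter is a multiple of a conjugate of
$y_2^k\partial_1$ or of $y_1^k\partial_1$. We treat $y_1^k\partial_1$ in the
$(y_1,y_2)$-plane. The rotated copies of $y_2^{k-1}y_1\partial_1$ have divergence
$l^{k-1}$, with $l$ an arbitrary unit linear form. Subtracting a combination of
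them leaves a divergence-free field. Its Hamiltonian is a combination of powers
$l^{k+1}$, so it is a combination of rotated copies of $y_2^k\partial_1$. This
proves the claim.

Fix a basis of each $\mathcal V_k$ consisting of such conjugates. Suppose that
$k\le m$, that $W$ is the product of an elementary word, and that
$W\circ F=\id+V+O(|y|^{k+1})$ with $V\in\mathcal V_k$. For $k=1$ this holds with
$W=\id$. Expand $V=\sum s_jV_j$ in the basis, and compose $W$ on the left with
the maps $\exp(-s_jV_j)$. Each of these is the product of an elementary word, and
equals $\id-s_jV_j+O(|y|^{k+1})$. The term of degree $k$ is thereby removed.
After $m$ steps we have a word of bounded length, with bounded coefficients,
whose product $W^0$ is such that $W^0\circ F-\id$ has zero $m$-jet at $y=0$ and
is bounded in $C^{m+1}$ on $Q_1$. No delay is needed if $F^\vv=0$.

Now conjugate this word by $(y,t)\mapsto(\varepsilon y,t)$. A profile $f$ becomes
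$\varepsilon^{-1}f(\varepsilon\,\cdot)$ for a shear, and
$f(\varepsilon\,\cdot)$ for an overshear or a delay. The profiles of our shears
and delays vanish at the origin, so the coefficients are bounded as stated. The
new product satisfies $W\circ F_\varepsilon=(W^0\circ F)_\varepsilon$, and
Taylor's formula gives the estimate.
\end{proof}

\subsection{Moves and gates}
Fix an odd increasing smooth diffeomorphism $\xi:(-2,2)\to\R$ with $\xi(y)=y$ on
$[-1,1]$ and $\xi(y)=\exp\exp\frac1{2-y}$ near $2$. The functions
$$
v=1/\xi',\qquad w=-\xi/\xi'
$$
are flat at $\pm2$, and we extend them by zero to smooth functions on $\R$. Let
$a^L$ be the time-$L$ map of $w\,\partial_y$. In the coordinate $\xi$ the field
$v\,\partial_y$ is constant and $a^L$ is multiplication by $e^{-L}$. Hence
\begin{equation}\label{eq:eigen}
(a^L)_*(v\,\partial_y)=e^{-L}\,v\,\partial_y .
\end{equation}
Although $a^L$ contracts exponentially, it expands very little (compare
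\cite{PS04}).

\begin{lemma}\label{lem:growth}
We have $0<(a^L)'\le C(1+L)^2$ for all $L\ge0$.
\end{lemma}

\begin{proof}
Near the ends of $(-2,2)$ we have $|w|=(2-|y|)^2\exp(-1/(2-|y|))$. The only zero
of $w$ in $(-2,2)$ is the origin, where $w'=-1$. Therefore $w'\le C|w|^{1/2}$ on
$\R$. If $w(y)=0$, this gives $(a^L)'(y)\le1$. Otherwise $u(L)=|w(a^Ly)|$
satisfies $u'\le Cu^{3/2}$, so that $u(0)^{-1/2}\le u(L)^{-1/2}+CL$. It follows
that $(a^L)'(y)=u(L)/u(0)\le(1+CL\sup|w|^{1/2})^2$.
\end{proof}

Fix also a smooth diffeomorphism $b$ of $\R$, supported in $(-2,2)$, with
$b(y)=\log(1+y)$ for $|y|\le1/2$. A \emph{type} is a pair $\alpha=(i,\nu)$ with
$1\le i\le d$ and $\nu\in\{0,1,2\}$. For $0<\rho\le1$ we put
$$
g^\rho_{(i,0)}=\id,\qquad g^\rho_{(i,1)}=b_i,\qquad
g^\rho_{(i,2)}(y,t)=(y,\,t-\rho y_i).
$$
We denote by $t^\rho_\alpha$ the last component of $g^\rho_\alpha$.

\begin{definition}
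Let $f\in C_c^\infty((-1,1)^{d-1})$ with $|f|\le1$. The \emph{move} of type
$\alpha=(i,\nu)$, scale $\rho$ and profile $f$ is the vector field
$$
U=(g^\rho_\alpha)^*\big(f(\hat y_i)\,v(y_i)\,\partial_i\big).
$$
The \emph{gate} of type $\alpha$, scale $\rho$ and strength $L$ is the map
$G^\rho_{\alpha,L}=a_i^L\circ g^\rho_\alpha$.
\end{definition}

A move is supported in $Q_2\times\R$. Its flow is equivariant, preserves
$t_\alpha^\rho$, and changes $t$ by at most $4\rho$. In the region
$|y_i|\le1/2$ we have, for $\nu=0,1,2$ respectively,
\begin{equation}\label{eq:core}
U=f\,\partial_i,\qquad U=f\cdot(1+y_i)\,\partial_i,\qquad
U=f\cdot(\partial_i+\rho\,\partial_t).
\end{equation}
A gate preserves $Q_3\times\R$. By \eqref{eq:eigen} it contracts all moves of its
type and scale: for every function $\vartheta$ of one variable,
\begin{equation}\label{eq:contract}
(G^\rho_{\alpha,L})_*\big(\vartheta(t^\rho_\alpha)\,U\big)
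=e^{-L}\,\vartheta(t)\,f(\hat y_i)\,v(y_i)\,\partial_i .
\end{equation}

The next statement turns a map which is close to linear into a gate. We let $J$
denote the identity or the reflection $y_1\mapsto-y_1$, according to the sign of
$\det A$.

\begin{proposition}\label{prop:gate}
For every integer $r\ge2$ there are $m,R,C$ such that the following holds for all
sufficiently large integers $\ell$. Put $\rho=e^{-\ell}$,
$\varepsilon=\rho^{1/2}$ and $L=r\ell$. Let $\alpha=(i,\nu)$ be a type, and let
$\Xi=A\circ F_\varepsilon$, where $F$ is $m$-normal and the matrix $A$ has its
singular values in $[\rho^2,1]$. Then there is an elementary word with these
properties.
\begin{enumerate}
\item[(a)] Its length is at most $C\ell^7$. On $[-2R,2R]^{d-1}$ all its profiles
satisfy $\|f\|_r\le\ell^{-4}$, and those of delays satisfy
$\|f\|_r\le C\varepsilon$.
\item[(b)] For every stage $W$ we have $(W\circ\Xi)^\hh(Q_3)\subset Q_R$, and on
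$Q_3$
$$
\|D(W\circ\Xi)^\hh\|\le C\ell^2,\qquad \|D(W\circ\Xi)^\vv\|\le C\varepsilon .
$$
\item[(c)] Its product $W$ satisfies $W\circ\Xi=E\circ G^\rho_{\alpha,L}$ on
$Q_3$, where $\|E-J\|_r\le\rho$ on $Q_3$.
\end{enumerate}
If $F^\vv=0$ and $\nu\ne2$, the word contains no delays.
\end{proposition}

\begin{proof}
If $\det A<0$ we treat $J\circ\Xi$ and conjugate the resulting word by $J$. So we
assume $\det A>0$. The word has three parts.

\emph{First part.} Write $A=O\Delta O'$, with $O,O'\in SO(d)$ and $\Delta$
diagonal with entries in $[\rho^2,1]$. We apply $O^{-1}$, then $\Delta^{-1}$,
then $O'^{-1}$. The rotations are written as bounded products of linear shears,
and $\Delta^{-1}$ as a product of $d$ overshears with constant profiles in
$[0,2\ell]$. For each stage $W$ the matrix $WA$ has bounded norm. At the end
$\Xi$ has become $F_\varepsilon$.

\emph{Second part.} We apply the word of Lemma~\ref{lem:jets}, with $m\ge r$
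chosen below. It turns $F_\varepsilon$ into a map at $C^r$ distance at most
$C_m\varepsilon^m$ from the identity on $Q_3$. Property (b) holds during the
first two parts, with constants depending on $m$.

\emph{Third part.} Put $\eta=e^{-\ell^2}$. If $\nu=1$ we apply the word of
Lemma~\ref{lem:onevar} for $c=b$. If $\nu=2$ we apply $g_\alpha^\rho$, which is a
delay of index different from $i$. Then, for any $\nu$, we apply $L$ copies of
the word of Lemma~\ref{lem:onevar} for $c=a^1$.

Let $\Psi_j$ be the map into which $\Xi$ has been turned after $j$ of these
copies. By \eqref{eq:comp} and \eqref{eq:diff} there is $C_0$, depending on $r$
but not on $m$, such that $|(G^\rho_{\alpha,L})^{-1}|_r\le e^{C_0L}$ and
\begin{equation}\label{eq:Psi}
\|\Psi_j-a_i^j\circ g^\rho_\alpha\|_r\le e^{C_0L}(C_m\varepsilon^m+\eta)
\quad\text{on }Q_3,\qquad 0\le j\le L,
\end{equation}
provided that the earlier images of $Q_3$ lie in $Q_4$. Fix
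$m\ge\max\{r,\,2r(r+1)C_0+4\}$. Then $e^{(r+1)C_0L}\varepsilon^m\le\rho^2$, and
for large $\ell$ the right side of \eqref{eq:Psi} is less than $1$. Since
$a_i^j\circ g_\alpha^\rho$ preserves $Q_3$, the proviso holds by induction on
$j$. Composing \eqref{eq:Psi} for $j=L$ with $(G^\rho_{\alpha,L})^{-1}$ gives
(c).

By \eqref{eq:Psi} and Lemma~\ref{lem:growth} we have
$\|D\Psi_j^\hh\|\le C\ell^2$. The bound on the stages in Lemma~\ref{lem:onevar}
then gives the horizontal estimates of (b) during the third part. In this part
the vertical component is changed only by the delay $g^\rho_\alpha$, which adds
$O(\rho)$ to its derivative.

We have now fixed $R$ and built a word of length $O(\ell)$. On
$[-2R,2R]^{d-1}$ its profiles have $C^r$ norm $O(\ell^2)$, and $O(\varepsilon)$
in the case of delays. Replace each letter $U$ by $K$ copies of $U/K$, where $K$
is a sufficiently large constant multiple of $\ell^6$. This changes neither the
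product nor the set of stages, and yields (a).
\end{proof}

\section{Towers along a Diophantine orbit}\label{sec:towers}

In this section and the next two, $\phi_\R$ is a smooth flow with generator $X$
on a manifold $M$ of dimension $d+1\ge3$. We assume that \eqref{eq:D} and
\eqref{eq:P} hold, with a common exponent $\tau$, for all $x$ in a non-empty
compact invariant set $\Lambda$. In particular $\Lambda$ contains no fixed point
and no periodic orbit.

\begin{lemma}\label{lem:poly}
For every $k$ there is $C_k$ such that, for all large $N$ and all $|t|\le N$, we
have $|\phi_t|_k\le N^{C_k}$ on the $N^{-3\tau-2}$-neighborhood of $\Lambda$.
\end{lemma}

\begin{proof}
It suffices to treat integer times, and by symmetry positive ones. Let
$x\in\Lambda$, $A_j=D\phi_j(x)$ and $\delta=N^{-3\tau-2}$. By \eqref{eq:P},
$\|A_j^{\pm1}\|\le CN^\tau$ for $0\le j\le N$. Around $\phi_jx$ use the chart
$u\mapsto\exp_{\phi_jx}(\delta A_ju)$, with $u\in T_xM$, $|u|\le2$. In these
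charts $\phi_1$ reads
$$
u\mapsto u+\delta^{-1}A_{j+1}^{-1}R_j(\delta A_ju),
$$
where the $R_j$ have zero $1$-jet at $0$ and are uniformly bounded in every
$C^k$. This map is within $O(\delta N^{3\tau})=O(N^{-2})$ of the identity in
$C^k$. A composition of at most $N$ such maps is defined on $|u|\le1$, and is
within $O(1/N)$ of the identity in $C^k$. Returning to the fixed atlas gives the
statement.
\end{proof}

We use the scales
$$
\ell_n=2^{10^n},\qquad \rho_n=e^{-\ell_n},\qquad N_{n+1}=\rho_n^{-2d-4},\qquad
P_n=\ell_{n+1}^8 ,
$$
$$
\lambda_n=N_{n+1}^{-2\tau-8}=\rho_n^{B},\qquad\text{where } B=(2d+4)(2\tau+8).
$$
The $n$-th tower will have width of order $\rho_n$ and length $2N_n$, and it will
carry $2P_n$ moves. The symbol $o(1)$ refers to $n\to\infty$. It may depend on a
fixed order of differentiation, and is uniform in all other variables. Since
$\ell_{n+1}=\ell_n^{10}$, every fixed power of $N_n$, $P_n$, $1/\rho_{n-1}$ or
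$1/\lambda_{n-1}$ is $\rho_n^{-o(1)}$.

The following is a version of quantitative recurrence \cite{Bo93}.

\begin{lemma}\label{lem:rec}
There is $p\in\Lambda$ such that, for all large $n$, at least $1/\rho_n$ even
integers $t\in(0,N_{n+1}/2]$ satisfy $\dist(\phi_tp,p)\le\rho_n^2$.
\end{lemma}

\begin{proof}
Let $\mu$ be an invariant probability measure on $\Lambda$. Partition $\Lambda$
into $O(\rho_n^{-2d-2})$ Borel sets of diameter at most $\rho_n^2$. For an
element $A$ of the partition, let $A'$ be the set of points of $A$ which return
to $A$ at fewer than $1/\rho_n$ even times in $(0,N_{n+1}/2]$. Any orbit visits
$A'$ at no more than $1+1/\rho_n$ even times in $[0,N_{n+1}/2]$, as one sees by
considering the first visit. Integrating, we get
$\mu(A')\le 8/(\rho_nN_{n+1})$. The union of the sets $A'$ thus has measure
$O(\rho_n)$, and the Borel--Cantelli lemma applies.
\end{proof}

Fix such a point $p$. Choose a transversal $\sigma:Q_1\to M$ with $\sigma(0)=p$,
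so small that $\Sigma(y,t)=\phi_t\sigma(y)$ is an embedding on
$Q_1\times[-1,1]$. Successive visits of an orbit to $\sigma(Q_1)$ are then more
than $2$ units of time apart. Let
$$
\mathcal R_n=\{q\in\R:\ |q|\le2N_{n+1},\ \phi_qp\in\sigma(Q_{1/2})\},
$$
and write $\phi_qp=\sigma(\zeta_q)$ for $q\in\mathcal R_n$.

There are $O(N_{n+1})$ points $\zeta_q$, and by \eqref{eq:D} their mutual
distances are at least a constant times $N_{n+1}^{-\tau}$. After a random
rotation, a given coordinate of a given unit vector is smaller than
$N_{n+1}^{-3}$ in absolute value with probability $O(N_{n+1}^{-3})$. Hence for
large $n$ there is $O_n\in SO(d)$ such that the points
$z_q=\rho_n^{-1}O_n^{-1}\zeta_q$ are separated in every coordinate:
\begin{equation}\label{eq:sep}
|z_{q,i}-z_{q',i}|\ge\lambda_n^{1/2}
\qquad\text{for all } i \text{ and all } q\ne q' \text{ in }\mathcal R_n .
\end{equation}
(Objects indexed by $q\in\mathcal R_n$ also depend on $n$.) By
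Lemma~\ref{lem:rec}, and since $2P_{n+1}\le1/\rho_n$, we can choose elements
$$
0=q_{n,0}<q_{n,1}<\dots<q_{n,2P_{n+1}}\le N_{n+1}/2+1
$$
of $\mathcal R_n$ for which $z_q\in Q_{1/4}$. We call these returns
\emph{marked}. Finally we define
$$
\kappa_n(y,t)=\Sigma(\rho_nO_ny,t),\qquad \Omega_n=Q_3\times[-N_n,N_n],\qquad
S_q(u,t)=(z_q+\lambda_nu,\,t).
$$
The $n$-th \emph{tower} is $\kappa_n(\Omega_n)$.

\begin{lemma}\label{lem:towers}
Fix $m$. For all large $n$ the following hold.
\begin{enumerate}
\item[(a)] The map $\kappa_n$ is an embedding of $\Omega_n$. It satisfies
$\partial_t\kappa_n=X\circ\kappa_n$ and
$$
\|\partial_y\kappa_n\|\le\rho_n^{1-o(1)},\qquad
|\kappa_n|_k\le\rho_n^{-o(1)},\qquad |\kappa_n^{-1}|_k\le\rho_n^{-1-o(1)} .
$$
\item[(b)] For each $q\in\mathcal R_n$ there is an equivariant map $T_q$ on $Q_3$
such that
$$
\kappa_{n+1}(y,q+t)=\kappa_n(T_q(y,t)).
$$
It has the form $T_q=S_q\circ A_q\circ(F_q)_\varepsilon$, where
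$\varepsilon=\rho_{n+1}^{1/2}$, the map $F_q$ is $m$-normal, and the singular
values of $A_q$ lie in $[\rho_{n+1}^2,1]$.
\item[(c)] If $\kappa_{n+1}(y,t)=\kappa_n(y',t')$ with $(y,t)\in\Omega_{n+1}$ and
$(y',t')\in\Omega_n$, then $(y',t')=T_q(y,t-q)$ for some $q\in\mathcal R_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $D\Sigma(y,t)=D\phi_t\circ D\Sigma(y,0)$. By Lemma~\ref{lem:poly},
$\Sigma$ and its local inverses have derivatives of size $\rho_n^{-o(1)}$ along
the tower, which gives the bounds. Suppose that two distinct points $(y,t)$ and
$(y',t')$ of $\Omega_n$ have the same image. Then $2<|t-t'|\le2N_n$ and
$\dist(\phi_tp,\phi_{t'}p)\le\rho_n^{1-o(1)}$, contrary to \eqref{eq:D}.

(b) For $|y|\le\rho_{n+1}^{1/3}$ write
$\phi_q\sigma(y)=\Sigma(\pi_q(y),\gamma_q(y))$, with $\pi_q(0)=\zeta_q$ and
$\gamma_q(0)=0$. By Lemma~\ref{lem:poly} this is well defined, and $|\pi_q|_k$
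and $|\gamma_q|_k$ are at most $\rho_{n+1}^{-o(1)}$. The same bound holds for
$\|D\pi_q(0)^{-1}\|$, because $D\pi_q(0)$ is the map induced by $D\phi_q(p)$
modulo the flow direction. Put $D_q=D\pi_q(0)O_{n+1}$ and
\begin{align*}
T_q(y,t)&=\big(\rho_n^{-1}O_n^{-1}\pi_q(\rho_{n+1}O_{n+1}y),\
t+\gamma_q(\rho_{n+1}O_{n+1}y)\big),\\
F_q(y,t)&=\big(\varepsilon^{-1}D_q^{-1}(\pi_q(\varepsilon O_{n+1}y)-\zeta_q),\
t+\gamma_q(\varepsilon O_{n+1}y)\big),\\
A_q&=\lambda_n^{-1}\rho_n^{-1}\rho_{n+1}\,O_n^{-1}D_q .
\end{align*}
The two identities follow by substitution. Moreover
$\|F_q-\id\|_{m+1}\le\rho_{n+1}^{1/2-o(1)}$, and the singular values of $A_q$
are $\rho_{n+1}^{1+o(1)}$.

(c) We have $\phi_{t-t'}\sigma(\rho_{n+1}O_{n+1}y)=\sigma(\rho_nO_ny')$. By
Lemma~\ref{lem:poly}, $\phi_{t-t'}p$ is within $\rho_{n+1}^{1/2}$ of this point.
Hence $t-t'=q+s$ with $q\in\mathcal R_n$ and $|s|\le1/4$. The equality now reads
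$\kappa_n(T_q(y,s))=\kappa_n(y',0)$. Since $\Sigma$ is injective on
$Q_1\times[-1,1]$, we get $T_q(y,s)=(y',0)$, which is the assertion.
\end{proof}

\section{Simultaneous construction of gates}\label{sec:words}

We now construct one word of moves for the $n$-th tower which produces a gate at
every marked passage of the $(n+1)$-th tower.

Let $\alpha(1),\alpha(2),\dots$ run periodically through the set of types. Define
$$
\alpha_n(0)=(1,0),\qquad
\alpha_n(j)=\alpha_n(2P_n+1-j)=\alpha(j)\quad\text{for }1\le j\le P_n .
$$
The $j$-th move in the $n$-th tower will have type $\alpha_n(j)$. These types are
fixed in advance, and a gate does not depend on the profile of the move it
contracts. For this reason the word of level $n$ can be chosen without knowing
the word of level $n+1$.

\begin{proposition}\label{prop:word}
Let $r\ge2$ be an integer. For all sufficiently large $n$ there is a word
$U_{n,1},\dots,U_{n,P_n}$, in which $U_{n,j}$ is a move of type $\alpha_n(j)$ and
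scale $\rho_n$, with the following properties.
\begin{enumerate}
\item[(i)] Its profiles satisfy $\|f\|_k\le\lambda_n^{-k}$ for $0\le k\le r$.
\item[(ii)] If $q\in\mathcal R_n$ is not marked, all the $U_{n,j}$ vanish on a
neighborhood of $T_q(Q_3\times\R)$.
\item[(iii)] If $q$ is marked, every stage $W$ satisfies
$\|\partial_y(W\circ T_q)\|\le1/\ell_{n+1}$ on $Q_3$.
\item[(iv)] If $q=q_{n,j}$, the product $W_n$ satisfies
$$
W_n\circ T_q=S_q\circ E_q\circ G_q\quad\text{on }Q_3 .
$$
Here $G_q$ is the gate of type $\alpha_{n+1}(j)$, scale $\rho_{n+1}$ and strength
$r\ell_{n+1}$, and $E_q$ is within $\rho_{n+1}$ of the identity or of a
reflection in $C^r$ on $Q_3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\ell=\ell_{n+1}$ and $\lambda=\lambda_n$. Constants may depend on $r$. For
each marked return $q=q_{n,j}$ apply Proposition~\ref{prop:gate} to
$\Xi_q=S_q^{-1}\circ T_q$ and the type $\alpha_{n+1}(j)$. This is possible by
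Lemma~\ref{lem:towers}(b). After inserting zero letters, we may assume that these
elementary words have a common length $O(\ell^7)$, and that at each position
their letters have the same kind and the same index.

Fix a smooth function $\chi$ on $\R^{d-1}$ which equals $1$ on $[-R,R]^{d-1}$ and
is supported in $(-2R,2R)^{d-1}$. Consider one position in the words. Let $i$ be
the index of the letters there, and let $f_q$ be their profiles. For a family of
functions $(\varphi_q)$ put
$$
\langle\varphi_q\rangle(\hat y_i)=\sum_{q\text{ marked}}
(\chi\varphi_q)\Big(\frac{\hat y_i-\hat z_{q,i}}{\lambda}\Big).
$$
By \eqref{eq:sep} the terms have disjoint supports, and these lie in
$(-1,1)^{d-1}$. We replace the letters at this position by one or two moves of
scale $\rho_n$, with the following types and profiles.
\begin{itemize}
\item For shears: type $(i,0)$ with profile $\langle\lambda f_q\rangle$.
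\item For overshears: type $(i,1)$ with profile $\langle f_q\rangle$, followed by
type $(i,0)$ with profile $\langle(1+z_{q,i})(1-e^{f_q})\rangle$.
\item For delays: type $(i,2)$ with profile $\langle f_q/\rho_n\rangle$, followed
by type $(i,0)$ with profile $\langle-f_q/\rho_n\rangle$.
\end{itemize}
By Proposition~\ref{prop:gate}(a), all the functions inside the brackets have
$C^r$ norm $O(\ell^{-4})$ on the support of $\chi$. For delays we use that
$\rho_{n+1}^{1/2}/\rho_n\le\ell^{-4}$. This gives (i).

Follow a point $S_q(u,t)$, with $q$ marked and $u\in Q_R$, under these one or two
moves. Its coordinates $\hat y_i$ do not change, so only the term of index $q$
acts on it, with $\chi=1$. Its coordinate $y_i$ stays in $[-1/2,1/2]$, so
\eqref{eq:core} applies. In the case of overshears the two moves send $y_i$ to
$$
e^{f_q}(1+y_i)-1+(1+z_{q,i})(1-e^{f_q})=z_{q,i}+e^{f_q}(y_i-z_{q,i}),
$$
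where $f_q=f_q(\hat u_i)$. In the case of delays they leave $y$ unchanged and add
$f_q$ to $t$. Thus in all three cases, in the coordinates $(u,t)$, they perform
exactly the letter of the $q$-th elementary word. Formula \eqref{eq:core} also
shows that every stage $\Theta$ of these one or two moves satisfies
\begin{equation}\label{eq:pair}
\|\partial_u(\Theta\circ S_q)\|\le C(\lambda+\ell^{-4})\le C\ell^{-4}
\quad\text{on }Q_R .
\end{equation}

Make this replacement at all positions. By Proposition~\ref{prop:gate}(b) the
successive images of $Q_3$ remain in $Q_R$ in the coordinates $u$, so the
preceding paragraph applies at every position. Then (iv) follows from
Proposition~\ref{prop:gate}(c). For any stage $W$ of the new word we have
$W\circ T_q=\Theta\circ S_q\circ W'\circ\Xi_q$ on $Q_3$, with $\Theta$ as in
\eqref{eq:pair} and $W'$ a stage of the $q$-th elementary word. Since
$\Theta\circ S_q$ is equivariant,
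$$
\|\partial_y(W\circ T_q)\|\le C\ell^{-4}\ell^2+C\rho_{n+1}^{1/2}\le1/\ell ,
$$
which is (iii). If $q$ is not marked, $T_q^\hh(Q_3)$ lies within $O(\lambda)$ of
$z_q$, and (ii) follows from \eqref{eq:sep}.

The word has length $O(\ell^7)$. Inserting zero moves, we give it the prescribed
sequence of types and the length $P_n=\ell^8$.
\end{proof}

\section{Convergence of the construction}\label{sec:limit}

\subsection{The approximating flows}
Fix a large $n_1$, and integers $2\le r_n\le n$ which tend to infinity so slowly
that Proposition~\ref{prop:word} holds with $r=r_n$ for all $n\ge n_1$. Fix the
corresponding words, and continue each of them by its inverse:
$$
U_{n,j}=-U_{n,2P_n+1-j}\qquad\text{for }P_n<j\le2P_n .
$$
The product of the doubled word is the identity, and each of its stages is a
stage of the original word. Starting from $t_{n_1-1}=0$, define the times
$$
s_{n,j}=q_{n-1,j}+t_{n-1}\quad(1\le j\le2P_n),\qquad t_n=s_{n,P_n}+1 .
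$$
Consecutive $s_{n,j}$ differ by more than $2$. By induction, they lie in
$[t_{n-1}+2,N_n-2]$ and $0\le t_n\le N_n-1$.

Let $\theta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1/4]$ and to $1$ on
$[1/4,\infty)$. We insert the move $U_{n,j}$ at time $s_{n,j}$. Precisely, with
$u_{n,j}=t^{\rho_n}_{\alpha_n(j)}-s_{n,j}$ we put, for $z\in\R^d\times\R$,
$$
\Phi_{n,j}(z)=\exp\big(\theta(u_{n,j}(z))\,U_{n,j}\big)(z),\qquad
Z_{n,j}=\theta'(u_{n,j})\,U_{n,j} .
$$
The function $u_{n,j}$ is constant along $U_{n,j}$, and $\partial_tu_{n,j}=1$.
Hence $\Phi_{n,j}$ is a diffeomorphism and
$(\Phi_{n,j})_*\partial_t=\partial_t+Z_{n,j}$. Let
$$
\tilde h_n=\Phi_{n,2P_n}\circ\dots\circ\Phi_{n,1} .
$$
All the factors together change $t$ by at most $8P_n\rho_n=\rho_n^{1-o(1)}$. So
if a point starts with $t\le s_{n,j}-1/2$, the $j$-th factor acts on it
trivially, and if it starts with $t\ge s_{n,j}+1/2$, the $j$-th factor acts as
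$\exp(U_{n,j})$. It follows that $\tilde h_n$ is supported in
$Q_2\times[t_{n-1}+1,N_n-1]$, and that
\begin{equation}\label{eq:hn}
\tilde h_n=W_n\ \text{ for }|t-t_n|\le\tfrac12,\qquad
(\tilde h_n)_*\partial_t=\partial_t+\sum_jZ_{n,j} .
\end{equation}
The fields $Z_{n,j}$ have disjoint supports, contained in the sets
$Q_2\times\{|t-s_{n,j}|<1/3\}$.

Let $h_n$ be the diffeomorphism of $M$ which equals
$\kappa_n\tilde h_n\kappa_n^{-1}$ on the $n$-th tower and the identity elsewhere.
For $n\ge n_0$, where $n_0\ge n_1$ will be taken large, put
$$
H_n=h_{n_0}\circ\dots\circ h_n,\qquad X_n=(H_n)_*X,
$$
and let $H_{n_0-1}=\id$, $X_{n_0-1}=X$. The estimates below are uniform in $n_0$.

\begin{lemma}\label{lem:crude}
We have $\sup\dist(h_n^{\pm1},\id)\le\rho_n^{1-o(1)}$. For every $k$, we have
$|H_n^{\pm1}|_k\le\rho_{n+2}^{-o(1)}$.
\end{lemma}

\begin{proof}
The map $\tilde h_n$ changes $y$ by a bounded amount and $t$ by
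$\rho_n^{1-o(1)}$, so the first bound follows from Lemma~\ref{lem:towers}(a).
Once $r_n\ge k$, Proposition~\ref{prop:word}(i) bounds $|\Phi_{n,j}^{\pm1}|_k$ by
a power of $1/\rho_n$ depending only on $k$. By \eqref{eq:comp} and
Lemma~\ref{lem:towers}(a), we get $\log|h_n^{\pm1}|_k\le C_k\ell_nP_n$. After
increasing $C_k$ this holds for all $n\ge n_1$. Applying \eqref{eq:comp} again,
$\log|H_n^{\pm1}|_k\le C_k\,n\,\ell_n\ell_{n+1}^8=o(\ell_{n+2})$.
\end{proof}

\subsection{Convergence of the vector fields}

\begin{lemma}\label{lem:fields}
For every $k$ and $n\ge n_0$, we have
$\|X_{n+1}-X_n\|_k\le\rho_{n+1}^{\,r_n-Bk-o(1)}$. In particular $X_n$ converges
in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
By \eqref{eq:hn},
$$
X_{n+1}-X_n=\sum_j(H_n\circ\kappa_{n+1})_*Z_{n+1,j},
$$
and the terms have disjoint supports. Fix $0\le j\le 2P_{n+1}$ and let
$q=q_{n,j}$. If $y\in Q_3$ and $|t-t_n|\le1/3$, then
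$T_q(y,t)\in Q_1\times[t_n-\frac12,t_n+\frac12]$. Lemma~\ref{lem:towers}(b),
\eqref{eq:hn} and Proposition~\ref{prop:word}(iv) therefore give, for such
$(y,t)$,
\begin{equation}\label{eq:factor}
H_n\circ\kappa_{n+1}(y,q+t)=\Gamma_q\circ G_q(y,t),\qquad
\Gamma_q=H_{n-1}\circ\kappa_n\circ S_q\circ E_q .
\end{equation}
The map $\Gamma_q$ involves $H_{n-1}$ but not $h_n$. By Lemmas~\ref{lem:crude}
and \ref{lem:towers}(a), as soon as $r_n\ge k+1$ we have
\begin{equation}\label{eq:Gamma}
|\Gamma_q^{\pm1}|_{k+1}\le\rho_{n+1}^{-o(1)} .
\end{equation}

Let now $j\ge1$. Since $s_{n+1,j}=q+t_n$, formula \eqref{eq:factor} is valid near
the support of $Z_{n+1,j}$. The gate $G_q$ has the same type $(i,\nu)$ and the
same scale as $U_{n+1,j}$, and its strength is $r_n\ell_{n+1}$. By
\eqref{eq:contract}, the $j$-th term of the sum equals
$$
\rho_{n+1}^{\,r_n}\;(\Gamma_q)_*\big(\theta'(t-t_n)\,f(\hat y_i)\,v(y_i)\,
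\partial_i\big),
$$
where $f$ is the profile of $U_{n+1,j}$. For large $n$ we have
$\|f\|_k\le\lambda_{n+1}^{-k}=\rho_{n+1}^{-Bk}$. Together with \eqref{eq:Gamma}
this proves the estimate. The series converges because $r_n\to\infty$.
\end{proof}

The first correction $X_{n_0}-X$ does not pass through a gate. It is nevertheless
small in $C^0$, by Lemma~\ref{lem:towers}(a), because the $y$-component of
$Z_{n_0,j}$ is bounded and its $t$-component is $O(\rho_{n_0})$. So if $n_0$ is
large,
\begin{equation}\label{eq:speed}
\|X_n\|_0\le\|X\|_0+1\qquad\text{for all }n .
\end{equation}

\subsection{Convergence of the conjugacies}
Lemma~\ref{lem:crude} does not suffice here, since its bound on the Lipschitz
constant of $H_{n-1}$ is much larger than $1/\rho_n$. We use instead the control
of all the stages in Proposition~\ref{prop:word}.

\begin{lemma}\label{lem:conj}
If $n_0$ is large, $H_n$ converges uniformly to a homeomorphism $H$. Moreover $H$
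tends uniformly to the identity as $n_0\to\infty$.
\end{lemma}

\begin{proof}
We first prove by induction that
\begin{equation}\label{eq:thin}
\|\partial_y(H_{n-1}\circ\kappa_n)\|\le\ell_n^{-1/2}\quad\text{on }\Omega_n,
\qquad n\ge n_0 .
\end{equation}
For $n=n_0$ this follows from Lemma~\ref{lem:towers}(a). Assume it for $n$. The
derivative $\partial_t(H_{n-1}\circ\kappa_n)$ is a value of $X_{n-1}$. By
\eqref{eq:speed}, the full derivative of $H_{n-1}\circ\kappa_n$ is thus bounded
on $\Omega_n$, by a constant independent of $n$ and $n_0$.

Let $z=(y,t)\in\Omega_{n+1}$. If $h_n$ is the identity near $\kappa_{n+1}(z)$,
then at $z$
$$
\|\partial_y(H_n\circ\kappa_{n+1})\|\le C\,|H_{n-1}|_1\,
\|\partial_y\kappa_{n+1}\|\le\rho_{n+1}^{1-o(1)} .
$$
Otherwise, by Lemma~\ref{lem:towers}(c) and Proposition~\ref{prop:word}(ii),
there is a marked return $q$ such that, near $z$,
$$
H_n\circ\kappa_{n+1}(y,t)=(H_{n-1}\circ\kappa_n)\circ\tilde h_n\circ T_q(y,t-q).
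$$
Near any point, $\tilde h_n$ equals $\Phi_{n,j}\circ W$ for some $j$, where $W$
is the product of the first $j-1$ letters. Locally, therefore,
$$
\tilde h_n\circ T_q=\exp(sU_{n,j})\circ W\circ T_q,\qquad
s=\theta(u_{n,j}\circ W\circ T_q).
$$
By Proposition~\ref{prop:word}(iii), the $y$-derivative of the right side at
fixed $s$ is at most $1/\ell_{n+1}$, and $\|\partial_ys\|\le C/\ell_{n+1}$. Moves
are uniformly bounded vector fields. Hence
$\|\partial_y(\tilde h_n\circ T_q)\|\le C/\ell_{n+1}$, and so
$\|\partial_y(H_n\circ\kappa_{n+1})\|\le C/\ell_{n+1}$ at $z$, with $C$
independent of $n$ and $n_0$. In both cases \eqref{eq:thin} follows for $n+1$.

The map $\tilde h_n$ preserves the convex set $\Omega_n$, and changes $y$ by a
bounded amount and $t$ by $\rho_n^{1-o(1)}$. By \eqref{eq:thin} and
\eqref{eq:speed},
$$
\sup\dist(H_n,H_{n-1})\le C\ell_n^{-1/2} .
$$
On the other hand $H_n^{-1}=h_n^{-1}\circ H_{n-1}^{-1}$, so that
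$\sup\dist(H_n^{-1},H_{n-1}^{-1})\le\rho_n^{1-o(1)}$ by Lemma~\ref{lem:crude}.
Both sequences converge uniformly, and their limits are inverse to each other.
The last assertion follows by summing the bounds from $n_0$ on.
\end{proof}

\subsection{Distortion of the limit}
The gates at the returns $q_{n,0}=0$ carry no move of the next level, and they
remain visible in the limit. Let $e_1=(1,0,\dots,0)$ and
$$
x_n=\kappa_{n+1}(0,t_n)=\phi_{t_n}p,\qquad x_n'=\kappa_{n+1}(e_1,t_n),\qquad
p_n=\kappa_{n+1}(e_1,0)=\phi_{-t_n}x_n' .
$$

\begin{lemma}\label{lem:distort}
For all large $n$,
$$
\dist(Hx_n,Hx_n')\le\rho_{n+1}^{\,r_n-1},\qquad
\dist(Hp_n,H\phi_tp)\ge\rho_{n+1}^3\quad\text{for all }|t|\le N_{n+1} .
$$
\end{lemma}

\begin{proof}
Write $\rho=\rho_{n+1}$ and $H=H_n\circ h_{n+1}\circ H'$. The map $H'$ is the
limit of the compositions $h_{n+2}\circ\dots\circ h_m$, so it moves points by at
most $\rho_{n+2}^{1/2}$. The support of $\tilde h_{n+1}$ lies in
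$\{t\ge t_n+1\}$. By Lemma~\ref{lem:towers}(a), $h_{n+1}$ is therefore the
identity on the balls of radius $\rho^2$ about $x_n$, $x_n'$ and $p_n$.

It follows from Lemma~\ref{lem:crude} that, at $x_n$ and $x_n'$, the values of
$H$ and $H_n$ differ by at most $\rho_{n+2}^{1/2-o(1)}\le\rho^{r_n}$. The gate
$G_0$ has type $(1,0)$. It fixes $(0,t_n)$ and sends $(e_1,t_n)$ to
$(\rho^{r_n}e_1,t_n)$. By \eqref{eq:factor} and \eqref{eq:Gamma},
$\dist(H_nx_n,H_nx_n')\le\rho^{r_n-o(1)}$. This proves the first inequality.

Let $D$ be the ball of radius $\rho^2$ about $p_n$. For $|t|\le N_{n+1}$ the
point $\phi_tp=\kappa_{n+1}(0,t)$ lies outside $D$, by
Lemma~\ref{lem:towers}(a). The map $h_n$ is the identity on the ball of radius
$\rho_n^2$ about $p$, which contains $D$. So $h_nh_{n+1}$ fixes $D$ pointwise and
preserves its complement. The images of $p_n$ and $\phi_tp$ under $h_nh_{n+1}H'$
are thus at distance at least $\rho^2/2$. Since
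$|H_{n-1}^{-1}|_1\le\rho^{-o(1)}$, the second inequality follows.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{Flows}
The following statement contains Theorem~\ref{thm:flows}, which is the case
$\Lambda=M$. It also contains Theorem~\ref{thm:local} for flows, since it shows
that the conjugacy $H$ is not bi-H\"older.

\begin{theorem}\label{thm:main}
Let $\phi_\R$ be a smooth flow on a manifold $M$ of dimension at least $3$.
Suppose that \eqref{eq:D} and \eqref{eq:P} hold on a non-empty compact invariant
set $\Lambda$. Then there is a homeomorphism $H$ of $M$, arbitrarily close to the
identity and supported in an arbitrarily small neighborhood of $\Lambda$, such
that:
\begin{enumerate}
\item the flow $\psi_t=H\circ\phi_t\circ H^{-1}$ is smooth, and is a $C^\infty$
limit of smooth conjugates of $\phi_\R$;
\item no bi-H\"older orbit equivalence from $\phi_\R$ to $\psi_\R$ maps $\Lambda$
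onto $H(\Lambda)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $H$ be given by Lemma~\ref{lem:conj}. The $n$-th tower lies within
$\rho_n^{1-o(1)}$ of $\Lambda$, so the conditions on the size and the support of
$H$ hold for large $n_0$. Let $\psi_\R$ be the flow of the smooth vector field
$\lim X_n$ of Lemma~\ref{lem:fields}. The flow of $X_n$ is $H_n\phi_tH_n^{-1}$,
and passing to the limit proves (1).

Suppose that $K$ is an orbit equivalence as in (2), with $K^{\pm1}$ H\"older of
exponent $\beta>0$. The homeomorphism $\Psi=K^{-1}\circ H$ preserves $\Lambda$
and maps orbits of $\phi_\R$ onto orbits of $\phi_\R$. We claim that there are a
neighborhood $\mathcal U$ of $\Lambda$ and a constant $C$ such that, whenever the
orbit segment from $x$ to $\phi_tx$ lies in $\mathcal U$,
\begin{equation}\label{eq:time}
\Psi^{\pm1}(\phi_tx)=\phi_{t'}\Psi^{\pm1}(x)
\qquad\text{for some }|t'|\le C(1+|t|).
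\end{equation}
Indeed, cover $\Lambda$ by finitely many open flow boxes of length at most $1$.
By uniform continuity there is $\delta>0$ such that $\Psi^{\pm1}$ sends every
orbit segment of length at most $\delta$ near $\Lambda$ into one of these boxes.
The image is a path in a single orbit, and an orbit meets the box in countably
many plaques. So the path lies in one plaque. Subdividing the segment from $x$ to
$\phi_tx$ gives \eqref{eq:time}.

Let $n$ be large and $\rho=\rho_{n+1}$. By Lemma~\ref{lem:distort}, the points
$\Psi x_n\in\Lambda$ and $\Psi x_n'$ are at distance at most
$C\rho^{\beta(r_n-1)}$. The orbit segment from $p_n$ to $x_n'$ lies in
$\mathcal U$ and has length $t_n\le N_n$. Using \eqref{eq:time} twice, we find
$t',t''=O(N_n)$ such that
$$
\Psi p_n=\phi_{t'}\Psi x_n',\qquad \phi_{t'}\Psi x_n=\Psi\phi_{t''}p .
$$
By Lemma~\ref{lem:poly} these two points are at distance at most
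$\rho^{\beta(r_n-1)-1}$. Applying $K$, we obtain
$$
\dist(Hp_n,H\phi_{t''}p)\le C\rho^{\beta^2(r_n-1)-\beta} .
$$
Since $|t''|\le N_{n+1}$ and $r_n\to\infty$, this contradicts
Lemma~\ref{lem:distort}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
We verify \eqref{eq:D} and \eqref{eq:P}. Both families of homogeneous flows have
the form $\phi_t(x)=x\exp(tU)$ on a compact quotient $\Gamma\backslash G$, with
$\operatorname{ad}U$ nilpotent. In a left-invariant frame
$D\phi_t=\exp(-t\operatorname{ad}U)$ is a polynomial in $t$, which gives
\eqref{eq:P}.

A nilflow projects smoothly onto a linear flow on the abelianized torus $\T^k$,
where $k\ge2$. The nilflow is called Diophantine when the frequency $\omega$ of
this linear flow satisfies $|\langle e,\omega\rangle|\ge c|e|^{-\tau}$ for all
$e\in\Z^k\setminus\{0\}$. Let $t\ge1$, and let $m\in\Z^k$ be a point nearest to
$t\omega$. If $m_1=0$, then $|t\omega-m|\ge|\omega_1|>0$. Otherwise
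$e=(m_2,-m_1,0,\dots,0)$ is non-zero, $|e|\le Ct$, and
$$
c(Ct)^{-\tau}\le|\langle e,\omega\rangle|
=t^{-1}|\langle e,t\omega-m\rangle|\le C|t\omega-m| .
$$
The projection is Lipschitz, so \eqref{eq:D} follows.

If $G$ is semisimple and $U\neq0$, the Jacobson--Morozov theorem gives $Y$ with
$[Y,U]=U$. Right translation by $\exp(sY)$ conjugates $\phi_t$ to
$\phi_{te^{-s}}$, and has Lipschitz constant at most $e^{C|s|}$. Choose
$t_0\in(0,1)$ so small that $c_0=\inf_x\dist(\phi_{t_0}x,x)$ is positive. Taking
$s=\log(t/t_0)$, we get $c_0\le(t/t_0)^C\dist(\phi_tx,x)$, which is
\eqref{eq:D}.

A smooth time change has the form $\phi_{u(x,t)}(x)$, where
$\int_0^{u(x,t)}f(\phi_sx)\,ds=t$ for a smooth positive function $f$. The ratio
$u/t$ lies between two positive constants, so \eqref{eq:D} is preserved.
Differentiating the defining identity shows that $d_xu$ grows at most
polynomially in $t$, so \eqref{eq:P} is preserved as well.
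\end{proof}

\subsection{Diffeomorphisms}

\begin{theorem}\label{thm:mainmaps}
Let $f$ be a smooth diffeomorphism of a manifold $M_0$ of dimension $d\ge2$.
Suppose that \eqref{eq:D} and \eqref{eq:P} hold on a non-empty compact invariant
set $\Lambda_0$. Then there is a homeomorphism $h$ of $M_0$, arbitrarily close to
the identity, such that $g=h\circ f\circ h^{-1}$ is a smooth diffeomorphism, and
no bi-H\"older conjugacy from $f$ to $g$ maps $\Lambda_0$ onto $h(\Lambda_0)$.
\end{theorem}

\begin{proof}
Let $\phi_\R$ be the suspension of $f$ with roof function $1$, on the mapping
torus $M\to\R/\Z$. It satisfies \eqref{eq:D} and \eqref{eq:P} on the suspension
$\Lambda$ of $\Lambda_0$. We carry out the construction with two special choices.

First, we take the transversal $\sigma$ inside the fiber of $p$. Then all return
times are integers, $\gamma_q=0$ and $F_q^\vv=0$. Second, we omit the types
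$(i,2)$ from the sequence $\alpha(j)$. By the last assertion of
Proposition~\ref{prop:gate}, no delays then occur in the proof of
Proposition~\ref{prop:word}, so that no moves of the omitted types are needed.

With these choices every $\tilde h_n$ preserves $t$. Hence the maps $h_n$ and $H$
preserve each fiber. Let $h$ and $g$ be the restrictions of $H$ and $\psi_1$ to
the fiber $M_0$. Then $g=hfh^{-1}$ is a smooth diffeomorphism. If $K_0$ were a
bi-H\"older conjugacy from $f$ to $g$ with $K_0(\Lambda_0)=h(\Lambda_0)$, then
$K(\phi_tx)=\psi_tK_0(x)$, for $x\in M_0$, would define a bi-H\"older conjugacy
of the flows with $K(\Lambda)=H(\Lambda)$. This is excluded by
Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
The first assertion is the case $\Lambda_0=M_0$ of Theorem~\ref{thm:mainmaps}.
It remains to see that a circle diffeomorphism $f$ satisfying \eqref{eq:D} is
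rigid. Having no fixed point, $f$ preserves orientation. Let $F$ be a lift, with
rotation number $\omega$. For $n\ge1$ and $m\in\Z$, the function $F^n(x)-x-m$ has
constant sign and absolute value at least $cn^{-\tau}$. Its mean with respect to
an invariant measure is $n\omega-m$, so $\omega$ is a Diophantine number. By
\cite{He79,Yo84}, a smooth circle diffeomorphism with Diophantine rotation number
is smoothly conjugate to the corresponding rotation. This applies to $f$ and to
every smooth diffeomorphism topologically conjugate to it. A homeomorphism
commuting with an irrational rotation is a rotation, so all conjugacies between
these maps are smooth diffeomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The conjugacies of Theorems~\ref{thm:main} and \ref{thm:mainmaps} are not
bi-H\"older, hence are not $C^1$ diffeomorphisms. For the example, let $f$ be
symplectic, and let $\Lambda_0$ be a smooth invariant Lagrangian torus on which
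$f$ is smoothly conjugate to a Diophantine translation. Then \eqref{eq:D} holds
on $\Lambda_0$. The maps $Df^n$ are uniformly bounded on $T\Lambda_0$, and also
on the quotient $TM_0/T\Lambda_0\simeq T^*\Lambda_0$. So they grow at most
linearly along $\Lambda_0$, and \eqref{eq:P} holds there.
\end{proof}

Gates distort volume exponentially, and the construction does not adapt directly
to the conservative setting. The following weakening of
Conjecture~\ref{conj:FK} is therefore not settled here.

\begin{question}
Let a smooth flow be topologically conjugate to a Diophantine Heisenberg nilflow.
Must the conjugacy be smooth if the flow preserves a smooth volume, or is real
analytic, or is sufficiently $C^\infty$ close to the nilflow?
\end{question}

\end{document}
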